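\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\cL{{\mathcal{L}}}
\newcommand\cA{{\mathcal{A}}}
\newcommand\re{{\operatorname{Re}}\,}
\newcommand\im{{\operatorname{Im}}\,}
\newcommand\sech{{\operatorname{sech}}}
\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[]{The inelasticity of all two-soliton collisions for the quartic and the mass critical generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the quartic and the mass critical generalized Korteweg-de Vries equations have no pure two-soliton, whatever the two speeds. A solution which is asymptotic to two solitons as $t\to+\infty$ is never asymptotic to a sum of solitons as $t\to-\infty$. The obstruction is a spatial tail with an explicit exponent, which we detect through the monodromy of the linearized equation around a complex singularity of the soliton.
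\end{abstract}

\maketitle

\section{Introduction}
In this paper, we study the collision of two solitons for the generalized Korteweg-de Vries (gKdV) equation
\begin{equation}\label{eq:gKdV}
\partial_t u+\partial_x^3u+\partial_x(u^p)=0,\qquad p\in\{4,5\},
\end{equation}
where $u$ is real-valued. The power $p=4$ is the first non-integrable one, and $p=5$ is the mass critical one. The equation is locally well-posed in $H^1$, with persistence of higher regularity \cite{KPV}. It conserves the mass $\int u^2$ and the energy $E(u)=\int\frac12u_x^2-\frac1{p+1}u^{p+1}$. Its solitons of speed $c>0$ are the solutions
$$R(t,x)=Q_c(x-ct-x_0),\quad Q_c(x):=c^{\frac1{p-1}}Q(\sqrt c\,x),\quad Q(x):=\Big(\frac{p+1}2\sech^2\big(\tfrac{p-1}2x\big)\Big)^{\frac1{p-1}}.$$

A global solution is expected to resolve, for large times, into solitons and a solution of the Airy equation $\partial_tv+\partial_x^3v=0$. The concentration-compactness approach to such statements has two parts. The first one extracts profiles, and for $p=5$ it rests on the linear profile decomposition for the Airy equation of Shao \cite{Shao}. The second one is a rigidity problem: one has to classify the solutions which emit no Airy wave in either time direction. For the scattering problem only one profile is involved. This reduction is due to Killip-Kwon-Shao-Visan \cite{KKSV}, and Dodson \cite{Dodson} proved the rigidity in the defocusing case. With two profiles, the first rigidity question is whether two solitons can collide and separate again without emitting any radiation.

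\begin{definition}[Multi-solitons]
A solution $u$ of \eqref{eq:gKdV}, continuous in $H^1$, is an \emph{outgoing $N$-soliton} if it is defined for all large $t$ and there are solitons $R_1,\ldots,R_N$ with speeds $0<c_1<\cdots<c_N$ such that
$$\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^NR_j(t)\Big\|_{H^1}=0.$$
\emph{Incoming $N$-solitons} are defined in the same way with $t\to-\infty$. A multi-soliton is \emph{pure} if it is both outgoing and incoming.
\end{definition}

The symmetry $u(t,x)\mapsto u(-t,-x)$ exchanges the two notions. Outgoing multi-solitons exist and are unique, by the following result.

\begin{theorem}[Martel \cite{Martel}]\label{thm:martel}
Given solitons $R_1,\ldots,R_N$ with distinct speeds, there is a unique outgoing multi-soliton $u$ asymptotic to their sum. Moreover, there is $\delta>0$ such that, for every $m\ge0$ and all large $t$,
\begin{equation}\label{eq:martel}
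\Big\|u(t)-\sum_{j=1}^NR_j(t)\Big\|_{H^m}\le C_me^{-\delta t}.
\end{equation}
\end{theorem}

In the integrable cases $p=2,3$, all these solutions are explicit and pure, see \cite{Miura}. For the other powers, the collisions are expected to be inelastic. For $p=4$, Martel-Merle proved this for two solitons when $c_1/c_2$ is small \cite{MM-annals} and when $c_1/c_2$ is close to $1$ \cite{MM-inv}, by constructing accurate approximate solutions in the collision region. Mu\~noz \cite{Munoz} extended the first result to small solitons for general nonlinearities. Later Martel-Merle \cite{MM-imrn} found an indirect argument, based on the spatial decay of the solution. It excludes pure $N$-solitons for $p=4$ under an explicit closeness condition on the speeds, which for $N=2$ reads $3/4<c_1/c_2<1$. To the best of our knowledge, the remaining ratios were open for $p=4$, and no ratio had been settled for $p=5$.

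Our main theorem has no restriction on the speeds.

\begin{theorem}[Inelasticity]\label{thm:main}
Let $p\in\{4,5\}$. An outgoing $2$-soliton of \eqref{eq:gKdV} is not an incoming $N$-soliton for any $N\ge1$.
\end{theorem}

In particular, if a solution decomposes in $H^1$ into solitons of distinct speeds and an Airy wave at each end of the time axis, with two solitons at one end, then at least one of the two Airy waves is nonzero. We will deduce Theorem \ref{thm:main} from the following lower bound, which involves no assumption on the behavior for negative times.

\begin{theorem}[The anomalous tail]\label{thm:tail}
Let $p\in\{4,5\}$, let $u$ be an outgoing $2$-soliton with speeds $c_1<c_2$, and let $t_0$ be any time in its lifespan. Set
$$\gamma_*:=\tfrac12\big(\sqrt{4c_2-3c_1}-\sqrt{c_1}\big)\in(0,\sqrt{c_2}).$$
\begin{itemize}
\item[(i)] If $R$ is zero or any soliton of speed $c_1$, then $e^{ax}(u(t_0)-R(t_0))\notin L^2$ for every $a>\gamma_*$.
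\item[(ii)] If $p=5$, then $e^{ax}u(t_0)\notin L^2$ for every $a>\sqrt{c_1}$.
\end{itemize}
\end{theorem}

\begin{remark}
For the KdV equation, the two-soliton differs from a suitable soliton of speed $c_1$ by $O(e^{-\sqrt{c_2}x})$ as $x\to+\infty$, so (i) fails. When $c_1>c_2/3$, we have $\gamma_*<\sqrt{c_1}$, and the anomalous tail is heavier than those of both solitons. This is the mechanism of \cite{MM-imrn}. When $c_1<c_2/3$, it is hidden under the tail of the slow soliton.
\end{remark}

\begin{remark}
We do not treat three or more solitons at both ends, nor the powers $p\ge6$, for which solitons have exponentially unstable modes. The proof is by contradiction and gives no lower bound on the size of the radiation.
\end{remark}

We now outline the proof in three steps. We normalize $c_2=1$ and $c_1=\gamma^2$, and set $y=x-t$.

At the first step, we expand $u$ near the fast soliton. The tail of the slow soliton reaches it in the form $e^{-\sigma t}e^{-\gamma y}$, where $\sigma=\gamma-\gamma^3$, and we obtain
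$$u=Q(y)+e^{-\sigma t}A(y)+\cdots.$$
Here $A$ solves a linear third order equation whose exponents at infinity are $-\gamma$, $-\gamma_*$ and $\gamma+\gamma_*$. The idea of looking for the mode $e^{-\gamma_*y}$ of $A$ in the right tail of $u$ comes from \cite{MM-imrn}.

At the second step, we show that $A$ inherits the spatial decay that $u$ has at one fixed time. When $c_1<c_2/3$, the first term of the expansion is not enough for this, because the mode $e^{-\gamma_*y}$ can also be produced by a forward evolution from rapidly decaying data. We carry the expansion beyond the order $e^{-2t/(3\sqrt3)}$, where $2/(3\sqrt3)$ is the critical value of $s-s^3$, and continue a Laplace transform analytically across the critical point.

At the third step, we prove that $A$ contains the mode $e^{-\gamma_*y}$ for every $\gamma\in(0,1)$. The equation for $A$ is not solved explicitly. We continue it around the complex singularity of $Q$ instead. The local exponents there include $-\frac2{p-1}$, which is an integer for $p=2,3$ but not for $p=4,5$. On the horizontal line through the singularity the potential is repulsive, and the required non-vanishing becomes a monotonicity property. The use of monodromy as an obstruction to integrability goes back to Ziglin \cite{Ziglin}.

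This paper is organized as follows: Section \ref{sec:notation} fixes the notation. In Section \ref{sec:behind}, we estimate the tail behind a multi-soliton. Sections \ref{sec:expansion}, \ref{sec:decay} and \ref{sec:ode} contain the three steps above. In Section \ref{sec:proof}, we prove Theorems \ref{thm:tail} and \ref{thm:main}.

\section{Notation}\label{sec:notation}
We write $X\lesssim Y$ for $|X|\le CY$, where $C$ may depend on the solution and on the fixed parameters, but not on time. Estimates in time are understood for $t\ge T$, with $T$ large.

For $a\in\R$, we set $\|v\|_{H^m_a}:=\|e^{ay}v\|_{H^m}$, $L^2_a:=H^0_a$ and $H^\infty_a:=\bigcap_mH^m_a$. Thus $a>0$ means decay on the right, and $a<0$ means decay on the left. We say that $v=O(e^{-\theta t})$ in $H^\infty_a$ if $\|v(t)\|_{H^m_a}\le C_me^{-\theta t}$ for every $m$. We will often use the product and interpolation inequalities
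\begin{align}
\|vw\|_{H^m_{a+b}}&\lesssim\|v\|_{H^m_a}\|w\|_{H^m_b},\qquad m\ge1,\nonumber\\
\|v\|_{H^m_{sa}}&\lesssim\|v\|_{L^2_a}^s\|v\|_{H^{m/(1-s)}}^{1-s},\qquad 0<s<1.\label{eq:interp}
\end{align}
They also hold for the corresponding spaces on $(0,\infty)$.

We set
$$k:=\frac{p-1}2,\qquad\alpha:=\frac1k\in(0,1),\qquad W(y):=pQ^{p-1}(y)=\frac{p(p+1)}2\sech^2(ky).$$
In a frame moving with speed $1$, the Airy equation and the linearization of \eqref{eq:gKdV} at $Q$ are generated by
$$\cL_0:=-\partial_y^3+\partial_y,\qquad\cL:=\cL_0-\partial_y(W\,\cdot)=\partial_yL,\qquad L:=-\partial_y^2+1-W.$$
We have $LQ'=0$. Since $p\le5$, a result of Weinstein \cite{Weinstein} gives
\begin{equation}\label{eq:weinstein}
\langle Lv,v\rangle\ge0\quad\text{for all }v\in H^1\text{ with }\langle v,Q\rangle=0.
\end{equation}

\section{Preliminary estimates: the tail behind a multi-soliton}\label{sec:behind}
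The use of exponential weights in this section follows Kato \cite{Kato} and Pego-Weinstein \cite{PW}. For related decay estimates on multi-solitons, see \cite{MM-imrn,CF}.

\begin{lemma}\label{le:semigroup}
Let $\kappa>0$, $m\ge0$ and $\omega>\max(0,\kappa^3-\kappa)$. Then $-\cL$ generates a semigroup on $H^m_{-\kappa}$, and
$$\|e^{-\tau\cL}v\|_{H^m_{-\kappa}}\lesssim e^{\omega\tau}\|v\|_{H^m_{-\kappa}},\qquad\tau\ge0.$$
\end{lemma}
\begin{proof}
After conjugation by the weight, $e^{-\tau\cL_0}$ is the Fourier multiplier $e^{\tau(\mu^3-\mu)}$ with $\mu=\kappa+i\xi$. Its modulus is $e^{\tau(\kappa^3-\kappa-3\kappa\xi^2)}$. Hence $e^{-\tau\cL_0}\partial_y(W\,\cdot)$ is compact for $\tau>0$, with norm $O(\tau^{-1/2})$ as $\tau\to0$. By the Duhamel formula, $e^{-\tau\cL}$ is well defined and is a compact perturbation of $e^{-\tau\cL_0}$. Its essential growth bound is therefore at most $\kappa^3-\kappa$. By \cite[Corollary IV.2.11]{EN}, it remains to exclude eigenvalues $\zeta$ of $-\cL$ with $\re\zeta>\max(0,\kappa^3-\kappa)$.

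For such $\zeta$, the equation $\mu^3-\mu=\zeta$ has no root with $0\le\re\mu\le\kappa$. So an eigenfunction $v\in L^2_{-\kappa}$ decays exponentially at both ends, together with its derivatives. Pairing $\partial_yLv=-\zeta v$ with $Q$ gives $\langle v,Q\rangle=0$. Pairing it with $Lv$ and taking real parts gives $\langle Lv,v\rangle=0$. By \eqref{eq:weinstein}, $Lv$ is a multiple of $Q$. Then $v$ is a multiple of $Q'$, so $Lv=0$ and $v=0$.
\end{proof}

Consequently, if $\partial_t\eps=\cL\eps+g$, and if $\eps$ and $g$ decay exponentially in time in $H^\infty_{-\kappa}$ for some $0<\kappa\le1$, then
\begin{equation}\label{eq:duhamel}
\eps(t)=-\int_t^\infty e^{-(t'-t)\cL}g(t')\,dt'.
\end{equation}
The semigroups for different weights agree on the intersections of the spaces. So \eqref{eq:duhamel} may be estimated with any weight for which the integral converges.

The next lemma says that, once the slowest soliton is removed, the left tail decays almost as fast as that of the second one.

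\begin{lemma}\label{le:behind}
Let $u$ be an outgoing $N$-soliton with $N\ge2$. For every $0\le\kappa<\sqrt{c_2}$ and every $m$,
$$\sup_{t\ge T}\big\|e^{-\kappa(x-c_2t)}\big(u(t)-R_1(t)\big)\big\|_{H^m}<\infty.$$
\end{lemma}
\begin{proof}
By scaling and translation, we assume $c_1=1$ and $R_1=Q(y)$, where $y=x-t$. Set $\eps:=u-\sum_jR_j$. For $j\ge2$ and $0\le\kappa<\sqrt{c_2}$, we have $R_j=O(e^{-\kappa(c_2-1)t})$ in $H^\infty_{-\kappa}$. It is enough to prove that, for the same $\kappa$,
\begin{equation}\label{eq:behind}
\eps=O(e^{-\kappa(c_2-1)t})\quad\text{in }H^\infty_{-\kappa}.
\end{equation}

We first treat small $\kappa$. We have $\partial_t\eps=\cL_0\eps-\partial_y(\eps^p+G)$, where $G$ is a homogeneous polynomial of degree $p$ in $\eps,R_1,\ldots,R_N$, each monomial of which contains some $R_j$. For $M>0$, let $\psi:=(M^{-1}+e^y)^{-1}$ and $I(t):=\int\psi\eps^2$. Then $|\psi'''|\le-\psi'$, and $\|\psi G_y\|_{L^2}\lesssim1$ uniformly in $M$. By \eqref{eq:martel},
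$$I'=-3\int\psi'\eps_y^2+\int(\psi'''-\psi')\eps^2-2\int\psi\eps\,\partial_y(\eps^p+G)\ge-Ce^{-\delta t}(1+I).$$
Since $I(t)\to0$, we get $I(t)\lesssim e^{-\delta t}$ uniformly in $M$. Letting $M\to\infty$ and using \eqref{eq:interp}, we find $\eps=O(e^{-\delta t/2})$ in $H^\infty_{-\kappa}$ for $0\le\kappa<1/2$. This gives \eqref{eq:behind} for small $\kappa$.

Next we write $\partial_t\eps=\cL\eps+g$, where $g=-\partial_y(u^p-\sum_jR_j^p-W\eps)$. Each monomial in the parenthesis contains either $\eps^2$ or some $R_j$ with $j\ge2$. Hence, if $0<\kappa<\sqrt{c_2}$ and \eqref{eq:behind} holds for $\kappa/2$, then $g=O(e^{-\kappa(c_2-1)t})$ in $H^\infty_{-\kappa}$. Since $\kappa(c_2-1)>\max(0,\kappa^3-\kappa)$, Lemma \ref{le:semigroup} and \eqref{eq:duhamel} give \eqref{eq:behind} for $\kappa$. Finitely many doublings complete the proof.
\end{proof}

We also need the standard propagation of decay on the right.

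\begin{lemma}\label{le:forward}
Let $u$ be an outgoing multi-soliton defined on $[t_0,\infty)$, and let $R$ be zero or a soliton. If $u(t_0)-R(t_0)\in L^2_a$ with $a>0$, then
$$\|u(t)-R(t)\|_{H^m_b}\le Ce^{C(t-t_0)}\quad\text{for }t\ge t_0,\ 0\le b<a,$$
where $C$ depends on $m$ and $b$.
\end{lemma}
\begin{proof}
The function $v=u-R$ solves $v_t+v_{xxx}+(Vv)_x=0$, where $V=\sum_{j=0}^{p-1}u^jR^{p-1-j}$. By \eqref{eq:martel} and persistence of regularity, $u$ is bounded in every $H^m$ on $[t_0,\infty)$. For $\psi=(M^{-1}+e^{-2ax})^{-1}$,
$$\frac d{dt}\int\psi v^2=-3\int\psi'v_x^2+\int(\psi'''+\psi'V-\psi V_x)v^2\le C\int\psi v^2,$$
uniformly in $M$. We let $M\to\infty$ and apply \eqref{eq:interp}.
\end{proof}

\section{The expansion near the fast soliton}\label{sec:expansion}
In this section and the next one, $u$ is an outgoing $2$-soliton. By scaling, we assume $c_2=1$ and $c_1=\gamma^2$ with $0<\gamma<1$. We set
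$$d:=1-\gamma^2,\qquad\sigma:=\gamma d,\qquad y:=x-t,$$
and regard all functions as functions of $(t,y)$. After translations in space and time, $R_2=Q(y)$ and $R_1=Q_{\gamma^2}(y+dt)$. In terms of $z:=e^{-\gamma y-\sigma t}$,
$$R_1=r_1z(1+z^{p-1})^{-\alpha},\qquad r_1>0.$$
Let $\sum_{j\ge1}r_jz^j$ be the Taylor series of this function of $z$. For all $\nu\ge0$, $m\ge0$ and $z>0$,
\begin{equation}\label{eq:taylor}
\Big|\partial_y^m\Big(R_1-\sum_{1\le j\le\nu}r_jz^j\Big)\Big|\lesssim z^\nu.
\end{equation}
Each power of $z$ gains decay in time and loses decay on the left. The following class keeps track of this exchange.

\begin{definition}
Let $0\le\lambda<1$. We write $v\in\cA_\lambda$ if
$$v(t,y)=\sum_{0\le n\gamma\le\lambda}e^{-n\sigma t}v_n(y)+\tilde v(t,y),$$
where the $n$ are integers, $v_n\in H^\infty_{-\kappa}$ for $0\le\kappa<1-n\gamma$, and $\tilde v=O(e^{-\lambda dt})$ in $H^\infty_{-\kappa}$ for $0\le\kappa<1-\lambda$.
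\end{definition}

The class $\cA_\lambda$ is an algebra, is stable under $\partial_y$, and contains $Q$. The coefficients $v_n$ with $n\gamma<\lambda$ are uniquely determined by $v$. We decrease $\delta$ in \eqref{eq:martel} so that $\delta\le\sigma$.

\begin{lemma}\label{le:products}
Let $0\le\lambda\le\lambda'<1$ with $\lambda'-\lambda\le\delta/d$, and let $v,w\in\cA_\lambda$. Then $R_1v\in\cA_{\lambda'}$. If $v$ and $w$ are $O(e^{-\delta t})$ in $H^\infty$, then $vw\in\cA_{\lambda'}$.
\end{lemma}
\begin{proof}
In the product $e^{-n\sigma t}v_nR_1$, we apply \eqref{eq:taylor} with $\nu=\lambda'/\gamma-n$. The main terms are $e^{-(n+j)\sigma t}r_je^{-j\gamma y}v_n$ with $(n+j)\gamma\le\lambda'$, and $e^{-j\gamma y}v_n\in H^\infty_{-\kappa}$ for $0\le\kappa<1-(n+j)\gamma$. The error is $e^{-\lambda'dt}e^{-(\lambda'-n\gamma)y}v_n$ times a function with bounded $y$-derivatives of all orders. So it is $O(e^{-\lambda'dt})$ in $H^\infty_{-\kappa}$ for $0\le\kappa<1-\lambda'$. Since $\lambda'-\lambda\le\gamma$, we also have $|\partial_y^mR_1|\lesssim e^{-(\lambda'-\lambda)(y+dt)}$, which gives the same bound for $R_1\tilde v$.

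For the second claim, we may take $v_0=w_0=0$. Then $v-\tilde v=O(e^{-\sigma t})$ in $H^\infty$, and
$$vw=(v-\tilde v)(w-\tilde w)+\tilde vw+(v-\tilde v)\tilde w.$$
The last two terms are $O(e^{-(\lambda d+\delta)t})$ in $H^\infty_{-\kappa}$ for $0\le\kappa<1-\lambda$. The first one is a finite sum of terms $e^{-(n+n')\sigma t}v_nw_{n'}$, each of which belongs to $\cA_{\lambda'}$.
\end{proof}

\begin{proposition}\label{pr:expansion}
Let $\eps:=u-R_1-Q$. Then $\eps\in\cA_\lambda$ for every $\lambda\in(0,1)\setminus\gamma\Z$. If $A_1\in H^\infty$ is the coefficient of $e^{-\sigma t}$ in this expansion, then $A:=r_1e^{-\gamma y}+A_1$ solves
\begin{equation}\label{eq:A}
(A''-A+WA)'=\sigma A.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{le:behind}, $\eps\in\cA_0$. By \eqref{eq:martel} and \eqref{eq:interp}, $\eps$ decays exponentially in time in $H^\infty_{-\kappa}$ for $0\le\kappa<1$. With $v:=Q+\eps$, we have $\partial_t\eps=\cL\eps+g$, where
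$$g=-\partial_y\big[(R_1+v)^p-R_1^p-v^p\big]-\partial_y\big[(Q+\eps)^p-Q^p-W\eps\big].$$
Suppose that $\eps\in\cA_\lambda$. Let $\lambda'\notin\gamma\Z$ satisfy $\lambda<\lambda'<1$ and $\lambda'-\lambda\le\delta/d$. The first bracket is a combination of the products $R_1^jv^{p-j}$ with $1\le j\le p-1$. The second one is a combination of the products $Q^{p-j}\eps^j$ with $j\ge2$. By Lemma \ref{le:products}, $g\in\cA_{\lambda'}$, and $g_0=0$.

We insert the expansion of $g$ into \eqref{eq:duhamel}. For $0<\kappa<1$, Lemma \ref{le:semigroup} holds with any $\omega>0$. Hence the term $e^{-n\sigma t}g_n$ contributes $e^{-n\sigma t}A_n$, where
$$A_n=-\int_0^\infty e^{-n\sigma\tau}e^{-\tau\cL}g_n\,d\tau\in H^\infty_{-\kappa},\qquad0<\kappa<1-n\gamma.$$
The remainder contributes $O(e^{-\lambda'dt})$ in $H^\infty_{-\kappa}$ for $0<\kappa<1-\lambda'$.

It remains to include $\kappa=0$. Since $W$ decays exponentially, the expansion just obtained shows that $g-\partial_y(W\eps)$ has an expansion of the same form in $H^\infty$. The group $e^{\tau\cL_0}$ is unitary on every $H^m$, and
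$$\eps(t)=-\int_t^\infty e^{-(t'-t)\cL_0}\big(g-\partial_y(W\eps)\big)(t')\,dt'.$$
So $\eps$ has such an expansion in $H^\infty$, necessarily with the same coefficients. Thus $\eps\in\cA_{\lambda'}$, and the first claim follows in finitely many steps.

Finally, $g_1=-\partial_y(Wr_1e^{-\gamma y})$ and $(\cL+\sigma)A_1=-g_1$. Since $(\cL_0+\sigma)e^{-\gamma y}=0$, we obtain $(\cL+\sigma)A=0$, which is \eqref{eq:A}.
\end{proof}

\section{The decay of the first coefficient}\label{sec:decay}
We now transfer spatial decay from $u$ to $A$.

\begin{proposition}\label{pr:transfer}
Let $0<a<1$ satisfy
\begin{equation}\label{eq:saddle}
\max_{0\le s\le a}(s-s^3)<d.
\end{equation}
Let $R$ be zero or a soliton of speed $\gamma^2$, and suppose that $u(t_0)-R(t_0)\in L^2_a$ for some $t_0$. Then there is $r\in\R$, with $r=0$ if $R=0$, such that
$$A-re^{-\gamma y}\in L^2_b(0,\infty)\quad\text{for all }0\le b<a.$$
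\end{proposition}
\begin{proof}
Fix $\theta_0<d$ larger than $\sigma$ and than the left side of \eqref{eq:saddle}. For $b\ge0$, we say that a function $v$ is \emph{$b$-regular} if, for some $\theta>\theta_0$,
$$v=\sum_{0\le n\sigma\le\theta_0}e^{-n\sigma t}v_n(y)+O(e^{-\theta t})\quad\text{in }H^\infty_b(0,\infty),$$
with $v_n\in H^\infty_b(0,\infty)$. The product of a $b$-regular and a $b'$-regular function is $(b+b')$-regular. Every soliton of speed $\gamma^2$ is $b$-regular for $0\le b<\gamma$, by its Taylor series in $z$. By Proposition \ref{pr:expansion} with $\lambda d>\theta_0$, the function $u$ is $0$-regular.

We set $v:=u-R$. Its coefficient $v_1$ has the form $A-re^{-\gamma y}$. So it is enough to prove that $v$ is $b$-regular for all $b<a$.

\emph{Step 1: a criterion.} Let $(Sw)(t):=w(t+1)$ and
$$\Delta:=\prod_{0\le n\sigma\le\theta_0}(S-e^{-n\sigma}).$$
This operator annihilates the finite sum above. Conversely, suppose that $w$ is $0$-regular, that it is bounded in $H^\infty_b(0,\infty)$ on bounded time intervals, and that $\Delta w=O(e^{-\theta t})$ in this space for some $\theta>\theta_0$. Solving the linear difference equation gives an expansion of $w$ in $H^\infty_b(0,\infty)$, with coefficients which are $1$-periodic in $t$. Comparison with the unweighted expansion shows that they do not depend on $t$. Hence $w$ is $b$-regular.

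\emph{Step 2: a small weight.} For some $\theta>\theta_0$, we have $\Delta v=O(e^{-\theta t})$ in $H^\infty(0,\infty)$. By Lemma \ref{le:forward}, $\Delta v=O(e^{Ct})$ in $L^2_{a/2}$. By \eqref{eq:interp} and Step 1, $v$ is $\eta$-regular for some $0<\eta<\gamma$. Then so are $u=v+R$ and $V:=\sum_{j=0}^{p-1}u^jR^{p-1-j}$.

\emph{Step 3: improving the weight.} Suppose that $v$ is $b$-regular, and let
$$b<b'<b_1<\min(a,b+\eta).$$
We will show that $v$ is $b'$-regular. Finitely many such steps complete the proof.

Let $\chi$ be smooth, with $\chi=0$ for $y\le1$ and $\chi=1$ for $y\ge2$. Then
$$(\partial_t-\cL_0)(\chi v)=-\chi\,\partial_y(Vv)-[\cL_0,\chi]v,$$
and the right side is $(b+\eta)$-regular. Applying $\Delta$, we see that $\rho:=\Delta(\chi v)$ solves $\partial_t\rho=\cL_0\rho+h$. Both $\rho$ and $h$ are supported in $y\ge1$, and for some $\theta>\theta_0$,
$$\rho=O(e^{-\theta t})\text{ in }L^2,\qquad h=O(e^{-\theta t})\text{ in }H^\infty_{b_1}.$$
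By Lemma \ref{le:forward}, $\rho$ is bounded in $H^\infty_{b_1}$ on bounded time intervals. So the Laplace transform $\widehat\rho(t,s):=\int e^{sy}\rho(t,y)\,dy$ is holomorphic for $\re s<b_1$, and
\begin{equation}\label{eq:laplace}
\partial_t\big(e^{(s-s^3)t}\widehat\rho\big)=e^{(s-s^3)t}\widehat h.
\end{equation}
For $s=\kappa+i\xi$, let $q(s):=\re(s-s^3)=\kappa-\kappa^3+3\kappa\xi^2$, and set
$$\Omega:=\{s:\ -1<\re s<b_1,\ q(s)<\theta\}.$$
By the choice of $\theta_0$, the open set $\Omega$ contains the real segment $(-1,b_1)$. Each vertical section of $\Omega$ is an interval containing a point of this segment. Thus $\Omega$ is connected. On $\Omega$, the function
$$\lim_{t\to\infty}e^{(s-s^3)t}\widehat\rho(t,s)=e^{(s-s^3)T}\widehat\rho(T,s)+\int_T^\infty e^{(s-s^3)t}\widehat h(t,s)\,dt$$
is holomorphic. It vanishes for $-1<\re s<0$, because there $q(s)\le0$ and $\widehat\rho(t,s)\to0$. Hence it vanishes on all of $\Omega$.

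Fix $\theta'\in(\theta_0,\theta)$, and let $\re s=b'$. If $q(s)\le\theta'$, we may integrate \eqref{eq:laplace} from $t=\infty$, and obtain
$$|\widehat\rho(t,s)|\le\int_t^\infty e^{\theta'(t'-t)}|\widehat h(t',s)|\,dt'.$$
If $q(s)>\theta'$, we integrate from $t=T$, and obtain
$$|\widehat\rho(t,s)|\le e^{-\theta'(t-T)}|\widehat\rho(T,s)|+\int_T^te^{-\theta'(t-t')}|\widehat h(t',s)|\,dt'.$$
By Plancherel's theorem on the line $\re s=b'$, it follows that $\rho=O(e^{-\theta't})$ in $H^\infty_{b'}$. By Step 1, $\chi v$ is $b'$-regular, and hence so is $v$.
\end{proof}

\section{The linearized equation in the complex plane}\label{sec:ode}
Let $0<\gamma<1$ and $\sigma=\gamma-\gamma^3$. If $A$ solves \eqref{eq:A}, then $B:=\sigma^{-1}(A''-A+WA)$ satisfies $B'=A$ and
\begin{equation}\label{eq:B}
B'''+(W-1)B'=\sigma B.
\end{equation}
The roots of $\mu^3-\mu=\sigma$ are $-\gamma$, $-\gamma_*$ and $\beta:=\gamma+\gamma_*$, where $\gamma_*\in(0,1)$ is determined by $\gamma^2+\gamma\gamma_*+\gamma_*^2=1$. This is the number of Theorem \ref{thm:tail} in our normalization. We have $\gamma<\gamma_*$ exactly when $\gamma<1/\sqrt3$. Since $(\beta+\gamma)^2=4-3\gamma_*^2$ and $(\beta+\gamma_*)^2=4-3\gamma^2$, any two roots differ by less than $2$, and $2<2k$.

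The potential $W$ is meromorphic and has period $i\pi/k$. Its poles are the translates of $y_*:=i\pi/(2k)$. For each root $\mu$, the Frobenius method in the variable $e^{\mp2ky}$ gives a solution
$$F^\pm_\mu(y)=e^{\mu y}\Big(1+\sum_{j\ge1}f^\pm_{\mu,j}e^{\mp2kjy}\Big),\qquad\pm\re y>0,$$
with real coefficients. It satisfies
\begin{equation}\label{eq:floquet}
F^\pm_\mu(y+i\pi/k)=e^{i\pi\mu/k}F^\pm_\mu(y).
\end{equation}
For each sign, these solutions form a basis. The only exception is $\gamma=\gamma_*$, where we add a solution asymptotic to $ye^{-\gamma y}$. The goal of this section is the following result.

\begin{proposition}\label{pr:ode}
Let $B$ be a solution of \eqref{eq:B} on $\R$ such that $B=F^-_{-\gamma}+C_-F^-_\beta$ for $y<0$, with some constant $C_-$.
\begin{itemize}
\item[(i)] On $y>0$, $B$ is not a multiple of $F^+_{-\gamma}$.
\item[(ii)] If $p=5$ and $\gamma<\gamma_*$, then on $y>0$, $B$ is not a multiple of $F^+_{-\gamma_*}$.
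\end{itemize}
\end{proposition}

We begin with the local structure at the pole. The function $\phi(\xi)=B(y_*\pm\xi)$ solves
\begin{equation}\label{eq:pole}
\phi'''=(1+W_*)\phi'+\varsigma\phi,\qquad W_*(\xi):=\frac{p(p+1)}{2\sinh^2(k\xi)},\qquad\varsigma=\pm\sigma.
\end{equation}
For $\varsigma=0$, the same equation is solved by $P(\xi):=\sinh^{-\alpha}(k\xi)$, since $Q$ is a multiple of $\cosh^{-\alpha}(ky)$. As $W_*\sim(\alpha+1)(\alpha+2)\xi^{-2}$, the origin is a regular singular point, with exponents
$$-\alpha,\qquad0,\qquad\alpha+3.$$
The first and the last are not integers. Hence there is a holomorphic solution $\phi_0$ with $\phi_0(0)=1$, and the equation forces $\phi_0'(0)=0$. Every solution has the form
\begin{equation}\label{eq:local}
\phi=\ell(\phi)\phi_0+\xi^{-\alpha}h_1(\xi)+\xi^{\alpha+3}h_2(\xi),
\end{equation}
where $h_1$ and $h_2$ are holomorphic near $0$. There is no logarithm. For $p=4$, no two exponents differ by an integer. For $p=5$, the exponents $-1/2$ and $7/2$ differ by $4$. But $W_*$ is even and the coefficient of $\xi^{1/2}$ vanishes, so the compatibility condition at the exponent $7/2$ does not involve $\varsigma$. It holds for $\varsigma=0$ because of the solution $P$.

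We call $\ell(\phi)$ the \emph{constant term} of the solution at $y_*$. It does not change under continuation around $y_*$.

\begin{lemma}\label{le:constant}
The constant terms of $F^-_\beta$ and $F^+_{-\gamma_*}$ at $y_*$ are nonzero.
\end{lemma}
\begin{proof}
Up to constant factors, $F^-_\beta(y_*-\xi)$ and $F^+_{-\gamma_*}(y_*+\xi)$ are real solutions $\phi$ of \eqref{eq:pole} on $(0,\infty)$, with
$$\phi=e^{-\mu\xi}\big(1+O(e^{-2k\xi})\big),\qquad\mu>0,\qquad\mu-\mu^3=\varsigma\ne0.$$
Let $\mu,\mu_2,\mu_3$ be the roots of the last equation, which are real. Let $K$ be the convolution on $[0,\infty)$ of $e^{\mu\tau}$, $e^{\mu_2\tau}$ and $e^{\mu_3\tau}$. Then $K\ge0$, $K(0)=0$ and $K'=\mu K+e^{\mu_2\tau}*e^{\mu_3\tau}\ge0$. Variation of constants from infinity gives
\begin{align*}
\phi(\xi)&=e^{-\mu\xi}-\int_\xi^\infty K(\xi'-\xi)W_*(\xi')\phi'(\xi')\,d\xi',\\
-\phi'(\xi)&=\mu e^{-\mu\xi}-\int_\xi^\infty K'(\xi'-\xi)W_*(\xi')\phi'(\xi')\,d\xi'.
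\end{align*}
We have $\phi'<0$ for large $\xi$, and the second formula shows that $\phi'$ cannot have a last zero. So $\phi'<0$ and $\phi>0$ on $(0,\infty)$.

From the equations for $\phi$ and $P$,
$$(P'\phi''-P''\phi')'=\varsigma P'\phi.$$
The right side does not vanish, and the Wronskian on the left tends to zero at infinity. So this Wronskian does not vanish either, and $\phi'/P'$ is strictly monotone on $(0,\infty)$. By \eqref{eq:local} and $\alpha<1$, there is a constant $c$ such that, as $\xi\to0^+$,
$$\phi'/P'\to c,\qquad\phi-cP\to\ell(\phi).$$
Therefore $(\phi-cP)'=P'(\phi'/P'-c)$ has a strict sign on $(0,\infty)$. Since $\phi-cP\to0$ at infinity, we conclude that $\ell(\phi)\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:ode}]
The solution $B$ is holomorphic in the strip $\Sigma:=\{|\im y|<\pi/(2k)\}$.

(i) Suppose that $B$ is a multiple of $F^+_{-\gamma}$ on the right. Let $B_r$ and $B_l$ be its continuations to $\Sigma+i\pi/k$ which pass to the right and to the left of $y_*$, respectively. By \eqref{eq:floquet},
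$$B_r(y)=e^{-i\pi\gamma/k}B(y-i\pi/k)$$
in this whole strip. In its left half, $B_l=F^-_{-\gamma}+C_-F^-_\beta$. Using \eqref{eq:floquet} again, we find there
$$B_l-B_r=C_-\big(1-e^{-i\pi(\beta+\gamma)/k}\big)F^-_\beta.$$
The factor in parentheses is nonzero, as $0<\beta+\gamma<2k$. The left side is the difference of two branches of the same solution, so its constant term at $y_*$ vanishes. By Lemma \ref{le:constant}, $C_-=0$.

It follows that $B_l=B_r$, so that $B$ is single-valued near $y_*$. By \eqref{eq:local}, it is holomorphic at $y_*$. Then $e^{\gamma y}B(y)$ extends to an entire function of period $i\pi/k$, which has finite limits as $\re y\to\pm\infty$. By Liouville's theorem, $B=e^{-\gamma y}$. This function does not solve \eqref{eq:B}, a contradiction.

(ii) Suppose that $B$ is a multiple of $F^+_{-\gamma_*}$ on the right. The multiple is nonzero, since $B\not\equiv0$. For $\xi>0$, let $\phi(\xi):=B(y_*+\xi)$ and $\psi(\xi):=B(y_*-\xi)$ be the boundary values from $\Sigma$. They solve \eqref{eq:pole} with $\varsigma=\sigma$ and $\varsigma=-\sigma$, respectively. So
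$$J:=\phi''\psi'-\phi'\psi''-\sigma\phi\psi$$
is constant. As $\xi\to\infty$, we have $J=O(e^{(\gamma-\gamma_*)\xi})$. Hence $J=0$.

Near $\xi=0$, we use \eqref{eq:local} with $\alpha=1/2$. With $m$ running over $-\frac12,\frac12,\frac32,\ldots$, we have
$$\phi=\ell\,\phi_0(\xi)+\sum_mb_m\xi^m,\qquad\psi=\ell\,\phi_0(-\xi)+\sum_me^{-i\pi m}b_m\xi^m.$$
The coefficient of $\xi^0$ in $J$ is
$$-\sigma\ell^2+\sum_{m+m'=3}mm'(m-m')e^{-i\pi m'}b_mb_{m'}-\sigma\sum_{m+m'=0}e^{-i\pi m'}b_mb_{m'}.$$
In the first sum, $m-m'$ is an even integer, so the summand is antisymmetric in $(m,m')$. The second sum has two terms, which cancel. Thus $\ell=0$, and this contradicts Lemma \ref{le:constant}.
\end{proof}

\section{Proof of Theorems \ref{thm:tail} and \ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:tail}]
We use the normalization of Section \ref{sec:expansion}. Let $A$ be given by Proposition \ref{pr:expansion}, and let $B$ be the corresponding solution of \eqref{eq:B}. Since $B'-r_1e^{-\gamma y}\in L^2$ and $r_1\ne0$, a nonzero multiple of $B$ has the form $F^-_{-\gamma}+C_-F^-_\beta$ on $y<0$. So Proposition \ref{pr:ode} applies to it.

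(i) Suppose that $u(t_0)-R(t_0)\in L^2_a$ for some $a>\gamma_*$. As this function is also in $L^2$, we may take $a$ as close to $\gamma_*$ as we like. We claim that \eqref{eq:saddle} then holds. If $\gamma_*\le1/\sqrt3$, the maximum of $s-s^3$ on $[0,\gamma_*]$ is $\sigma=\gamma d<d$. If $\gamma_*>1/\sqrt3$, then $\gamma<1/\sqrt3$, and
\begin{equation}\label{eq:smallgamma}
\max_{s\ge0}(s-s^3)=\frac2{3\sqrt3}<\frac23<d.
\end{equation}
By Proposition \ref{pr:transfer}, $B'-re^{-\gamma y}\in L^2_b(0,\infty)$ for some $r$ and some $b\in(\gamma_*,1)$. Expanding $B$ in the basis at $+\infty$, we see that it is a multiple of $F^+_{-\gamma}$. This includes the case $\gamma=\gamma_*$, where the solution asymptotic to $ye^{-\gamma y}$ is excluded. We have contradicted Proposition \ref{pr:ode}(i).

(ii) If $\gamma\ge\gamma_*$, the claim follows from (i) with $R=0$. Let $\gamma<\gamma_*$, and suppose that $u(t_0)\in L^2_a$ for some $a\in(\gamma,1)$. By \eqref{eq:smallgamma} and Proposition \ref{pr:transfer} with $R=0$, we have $B'\in L^2_b(0,\infty)$ for some $b>\gamma$. So $B$ is a multiple of $F^+_{-\gamma_*}$, which contradicts Proposition \ref{pr:ode}(ii).
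\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $u$ is an outgoing $2$-soliton with speeds $c_1^+<c_2^+$, and an incoming $N$-soliton with solitons $R_j^-$ of speeds $c_1^-<\cdots<c_N^-$. If $N=1$, then $u$ is a soliton by the uniqueness in Theorem \ref{thm:martel}, which is absurd. So $N\ge2$. We apply Lemma \ref{le:behind} to $u(-t,-x)$, and then Lemma \ref{le:forward}. This gives
\begin{equation}\label{eq:right}
u(t)-R_1^-(t)\in L^2_a\quad\text{for all }t\in\R,\ 0\le a<\sqrt{c_2^-}.
\end{equation}
We claim that $N=2$ and $c_1^-=c_1^+$.

\emph{Case I: $p=5$.} All solitons have the same mass, so $N=2$. If $c_1^-\ne c_1^+$, we may assume $c_1^+<c_1^-$, after replacing $u$ with $u(-t,-x)$ if necessary. By \eqref{eq:right}, $u(t)\in L^2_a$ for all $0\le a<\sqrt{c_1^-}$. This contradicts Theorem \ref{thm:tail}(ii).

\emph{Case II: $p=4$.} As in \cite{MM-imrn}, we use three conservation laws. By Lemmas \ref{le:behind} and \ref{le:forward} and their reflections, there is $\eta>0$ such that the norms of $u(t)$ in $H^2_{\pm\eta}$ grow at most exponentially in $|t|$. In particular, $\int u\,dx$ is conserved. Interpolating with \eqref{eq:martel}, we see that the differences between $u$ and the two sums of solitons tend to zero in $L^2_{\pm\eta'}$ for small $\eta'>0$, hence in $L^1$. Now
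$$\int Q_c=c^{-1/6}\int Q,\qquad\int Q_c^2=c^{1/6}\int Q^2,\qquad E(Q_c)=c^{7/6}E(Q),$$
and $E(Q)\ne0$. We scale so that $c_2^+=1$, and set $m:=(c_1^+)^{1/6}<1$ and $n_j:=(c_j^-)^{1/6}$. Then
$$\sum_{j=1}^N\frac1{n_j}=1+\frac1m,\qquad\sum_{j=1}^Nn_j=1+m,\qquad\sum_{j=1}^Nn_j^7=1+m^7.$$
The last two identities give $n_N^6(1+m)>1$. So $n_N>1-m/6$, and $\sum_{j<N}n_j<7m/6$. If $N\ge3$, the Cauchy-Schwarz inequality yields
$$\sum_{j<N}\frac1{n_j}>\frac{24}{7m}>1+\frac1m,$$
which is impossible. Hence $N=2$. The first two identities now give $n_1+n_2=1+m$ and $n_1n_2=m$, so $n_1=m$. The claim is proved.

In both cases we may assume $c_2^+\le c_2^-$, again after replacing $u$ with $u(-t,-x)$ if necessary. Then $R_1^-$ is a soliton of speed $c_1^+$, and \eqref{eq:right} holds for all $0\le a<\sqrt{c_2^+}$. Since $\gamma_*<\sqrt{c_2^+}$, this contradicts Theorem \ref{thm:tail}(i). The proof of Theorem \ref{thm:main} is complete.
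\end{proof}

\end{document}
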